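# Quasinormal modes of the Schwarzschild black hole. Simplicity and exact enumeration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quasinormal frequencies of a Schwarzschild black hole are customarily labelled by an overtone number and treated as simple poles of the Green function. We prove that this picture is correct for scalar, electromagnetic and gravitational perturbations, for all angular momenta $\ell$ and all overtones. Every frequency is simple and solves an exact quantization rule $\Psi(\omega)=-2\pi i(n+1/2)$, where $\Psi$ is a conformal map. Each $n\ge0$ occurs exactly once, except that in the gravitational case $n=(\ell-1)\ell(\ell+1)(\ell+2)/3$ is absent. We also show that the reflection coefficient has no complex zeros, that the greybody factors increase strictly with the frequency, and that all scalar frequencies satisfy $|\operatorname{Re}\omega|>\ln3/(8\pi M)$. The proofs identify the reflection coefficient with the Jost function of a Jacobi equation with increasing coefficients in the critical case.

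## 1. Introduction. Basic definitions

### 1.1. The Regge–Wheeler equation

In units where the mass is $M=1/2$, perturbations of spin $s\in\{0,1,2\}$ and integer angular momentum $\ell\ge s$ obey the equation
$$-\psi''+V\psi=\omega^2\psi,\qquad V=\Big(1-\frac1r\Big)\Big(\frac{\lambda}{r^2}+\frac{1-s^2}{r^3}\Big),\qquad \lambda=\ell(\ell+1).\tag{1.1}$$
Here $r>1$. Derivatives and Wronskians $W[f,g]=fg'-f'g$ are taken in the variable $x=r+\ln(r-1)$. The potential is positive and integrable in $x$.

As an equation in $r$, (1.1) has regular singular points $0,1$ and an irregular one at infinity. The standard theory ([19], Chapters 5 and 7) provides two solutions.

The first is $\psi_-(\omega)=e^{-i\omega x}g$, where $g$ is holomorphic at $r=1$ and equals $1$ there. It is meromorphic in $\omega$, with possible poles at $-ik/2$, $k=1,2,\dots$.

The second satisfies $\psi_+(\omega)\sim e^{i\omega x}$ as $r\to\infty$ in the sector $0\le\arg\omega+\arg r\le\pi$. It is analytic in $\omega\neq0$ for $-\pi/2\le\arg\omega\le3\pi/2$.

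We set
$$A(\omega)=\frac{W[\psi_-(\omega),\psi_+(\omega)]}{2i\omega},\qquad B(\omega)=-\frac{W[\psi_-(\omega),\psi_+(-\omega)]}{2i\omega}.$$
These functions are meromorphic in the planes cut along $i(-\infty,0]$ and $i[0,\infty)$, respectively. For real $\omega\ne0$, the transmission and reflection coefficients are $1/A$ and $B/A$. The usual scattering relations
$$\psi_+(\omega)=A(\omega)\psi_-(-\omega)-B(-\omega)\psi_-(\omega),\tag{1.2}$$
$$A(\omega)A(-\omega)=1+G(\omega),\qquad G(\omega):=B(\omega)B(-\omega),\tag{1.3}$$
extend by analyticity to the half-plane $\Pi=\{\operatorname{Re}\omega>0\}$.

### 1.2. Quasinormal modes

*Quasinormal frequencies* are the zeros of $A$ in its cut plane. They are symmetric under $\omega\mapsto-\bar\omega$. Since $V>0$ and $|A|\ge1$ on the real axis, they lie in the open lower half-plane.

These frequencies have been computed since the work of Chandrasekhar and Detweiler [5] and Leaver [10]; see the survey [3]. The computations suggest that, for each $\ell$, those in $\Pi$ form one sequence of simple zeros ordered by damping. Simplicity is presupposed in the residue expansion of the Green function and in the definition of the excitation factors [11]. It does not follow from general principles, since the problem is not self-adjoint. For rotating black holes, different overtones can come very close to each other (see, e.g., [8]).

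For $s=2$ there is an additional question, about the algebraically special frequency [4]
$$\omega_*=-in_*/2,\qquad n_*=\lambda(\lambda-2)/3=(\ell-1)\ell(\ell+1)(\ell+2)/3\in\mathbb N.$$
For $\ell=2$, Leaver's computation placed the overtone $n=8$ almost at $\omega_*$. Maassen van den Brink [13] showed that $\omega_*$ itself is not a zero of $A$. Leung et al. [12] found evidence of a nearby zero on the second sheet.

### 1.3. Asymptotic results

The mathematical theory goes back to Bachelot and Motet-Bachelot [2]. Sá Barreto and Zworski [20] located the frequencies in a fixed strip as $\ell\to\infty$. Hitrik and Zworski [7] proved a Bohr–Sommerfeld rule for large $\ell$, $|\omega|>c\ell$ and small $|\arg\omega|$. This is the closest earlier theorem. The threshold region and the counting problem were studied by Stucker [21].

In the opposite regime, where $\ell$ is fixed and $s=0,2$, the formula
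$$\omega_n\approx\frac{\ln3}{4\pi}-\frac i2\Big(n+\frac12\Big),\qquad n\to\infty,\tag{1.4}$$
was found numerically by Nollert [18] and derived in the physics literature by Motl [15] and by Motl and Neitzke [16].

These descriptions of individual frequencies are asymptotic. To our knowledge, neither the simplicity of all frequencies nor their complete enumeration has been proved for any value of $\ell$. We prove both for every $\ell$.

### 1.4. Scheme of the approach

Our starting point is Yafaev's treatment [23] of Jacobi equations in the critical case, where the two characteristic roots merge at infinity. It combines an explicit Ansatz, a multiplicative change of variables and a Volterra equation whose kernel is estimated by summation by parts. The resulting Jost solutions are continuous up to the continuous spectrum. The main steps here are as follows.

A. The Taylor coefficients of $g$ obey a recurrence of Leaver's type [10]. It is a critical Jacobi equation with the spectral parameter in the off-diagonal entries. The method of [23] yields its Jost function $D$, which coincides with $B$ up to explicit factors.

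B. The associated polynomials have only positive zeros. Hence $D$ does not vanish.

C. The phase of $D$ on its cut is monotone. This follows from a virial inequality for a weighted Turán determinant (cf. [6]), modelled on commutator arguments for the time delay [9].

D. A monotone boundary phase produces a conformal map, as in Marchenko–Ostrovskii theory [14]. This gives simplicity.

E. An identity obtained by passing around $r=0$ shows which overtones exist. The use of this singularity and of (1.3) at complex frequencies is borrowed from [13, 16, 17].

The results are stated in Sect. 2. Step A occupies Sect. 3, and steps B and C occupy Sect. 4. The identity of step E is derived in Sect. 5. The proofs are completed in Sect. 6.

## 2. Main results

### 2.1. A conformal map

**Theorem 2.1.** *Let $s\in\{0,1,2\}$ and $\ell\ge s$. The function $B$ has no zeros in its cut plane. The branch of $\Psi=-\ln G$ in $\Pi$ which is real for $\omega>0$ satisfies*
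$$\frac{d\Psi}{d\omega}=\pi+\frac\kappa\omega+\int_{(0,\infty)}\frac{8\omega\,d\sigma(t)}{t^2+4\omega^2},\tag{2.1}$$
*where $\kappa\ge2$ and $\sigma$ is a positive measure with $\int(1+t^2)^{-1}d\sigma<\infty$. In particular, $\operatorname{Re}(d\Psi/d\omega)>\pi$, and $\Psi$ is univalent in $\Pi$.*

Zeros of $B$ are known as total transmission modes; see [1]. Since $|A|^{-2}=(1+e^{-\Psi})^{-1}$ for $\omega>0$, we also obtain

**Corollary 2.2.** *The greybody factor $|A(\omega)|^{-2}$ is strictly increasing on $(0,\infty)$.*

### 2.2. Quasinormal frequencies

**Theorem 2.3.** *Let $s\in\{0,1,2\}$ and $\ell\ge s$.*

*$1^0$ All quasinormal frequencies are simple zeros of $A$. The boundary values of $A$ on the edges of its cut do not vanish.*

*$2^0$ The frequencies in $\Pi$ are exactly the solutions $\omega_n$ of the equations*
$$\Psi(\omega_n)=-2\pi i(n+1/2),\qquad n=0,1,2,\dots\tag{2.2}$$
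*If $s=0$ or $s=1$, each of these equations has exactly one solution. If $s=2$, the same is true for $n\ne n_*$, and there is no solution for $n=n_*$.*

*$3^0$ If $n>m$, then $\operatorname{Im}\omega_n<\operatorname{Im}\omega_m$.*

Thus the missing gravitational overtones are $n_*=8,40,120,\dots$ for $\ell=2,3,4,\dots$.

In the scalar case, the constant in (1.4) bounds the whole spectrum.

**Theorem 2.4.** *If $s=0$, then $\operatorname{Re}\omega_n>\ln3/(4\pi)$ for all $\ell$ and $n$.*

According to (1.4), this constant is optimal. We do not use (1.4) below.

## 3. Jost solutions

In this section and in Sect. 4.1, $\lambda\ge0$ may be any real number.

### 3.1. The Jacobi equation

Put
$$z=-2i\omega,\qquad w=-z,\qquad \zeta=1-1/r,\qquad \Lambda=\lambda+1-s^2.$$
Since $d/dx=\zeta(1-\zeta)^2d/d\zeta$, the substitution $\psi=e^{zx/2}g$ turns (1.1) into
$$\big(\zeta(1-\zeta)^2g_\zeta\big)_\zeta+zg_\zeta=\big(\lambda+(1-s^2)(1-\zeta)\big)g.\tag{3.1}$$
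For $\psi_-$ we have $g=\sum_{n\ge0}g_n\zeta^n$ in $|\zeta|<1$, where $g_{-1}=0$, $g_0=1$ and
$$(n+1)(n+1+z)g_{n+1}-b_ng_n+(n^2-s^2)g_{n-1}=0,\qquad b_n=2n(n+1)+\Lambda.\tag{3.2}$$
Define polynomials $P_n(z)$ by $P_{s-1}=0$, $P_s=1$ and
$$P_{n+1}=b_nP_n-c_nP_{n-1},\qquad c_n=n(n+z)(n^2-s^2).\tag{3.3}$$
The last coefficient in (3.2) vanishes for $n=s$. Therefore
$$g_n=\frac{Q(z)P_n(z)}{n!\,(1+z)_n},\quad n\ge s,\qquad Q(z)=\begin{cases}1,&s=0,\\ \lambda,&s=1,\\ \lambda(\lambda-2)+3z,&s=2,\end{cases}\tag{3.4}$$
where $(1+z)_n=(1+z)\cdots(n+z)$.

For $n>s$, the sequence $p_n=P_n/(n!)^2$ satisfies
$$p_{n+1}-\delta_np_n+\gamma_np_{n-1}=0,\qquad \delta_n=2-\frac2n+O(n^{-2}),\quad \gamma_n=1+\frac{z-2}n+O(n^{-2}).\tag{3.5}$$
Both characteristic roots tend to $1$, so that we are in the critical case.

### 3.2. Ansatz and Volterra equation

Let $\mathbb C_0=\mathbb C\setminus[0,\infty)$, and let $\mathbb C_0^*$ be this set together with the two edges $t\pm i0$, $t>0$. Powers of $w$ are defined by $|\arg w|\le\pi$. Our Ansatz is
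$$\mathcal A_n=n^\alpha e^{-2\sqrt{wn}},\qquad \alpha=z/2-3/4.$$

**Theorem 3.1.** *For $z$ in a compact subset of $\mathbb C_0^*$ and large $n$, equation (3.5) has a solution $f_n=\mathcal A_nu_n$ such that, uniformly in $z$,*
$$u_n\to1,\qquad u_{n+1}-u_n=O(n^{-1}).$$
*It is analytic in $z$ off the cut and continuous up to the cut.*

*Proof.* Set $\theta_n=-\sqrt{w/n}+\alpha/n$. Then
$$\ln(\mathcal A_{n\pm1}/\mathcal A_n)=\pm\theta_n+\tfrac14\sqrt w\,n^{-3/2}+O(n^{-2}).$$
Consequently,
$$\frac{\mathcal A_{n+1}-\delta_n\mathcal A_n+\gamma_n\mathcal A_{n-1}}{\mathcal A_n}=\frac{w+z}n+\frac{\sqrt w\,(z-3/2-2\alpha)}{n^{3/2}}+O(n^{-2})=O(n^{-2}).$$
Thus (3.5) for $f_n$ is equivalent to
$$L_n(u_{n+1}-u_n)-(u_n-u_{n-1})=R_nu_n,\tag{3.6}$$
where $R_n=O(n^{-2})$ and
$$L_n=\frac{\mathcal A_{n+1}}{\gamma_n\mathcal A_{n-1}}=\exp\Big(-2\sqrt{w/n}+\frac1{2n}+O(n^{-2})\Big).$$

Let $X_n=L_{n_0}\cdots L_n$. Since $\operatorname{Re}\sqrt w\ge0$, we have $|X_m/X_n|\le C(m/n)^{1/2}$ for $m\ge n$. Consider the equation
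$$u_n=1+\sum_{m>n}K_{n,m}R_mu_m,\qquad K_{n,m}=X_{m-1}\sum_{j=n}^{m-1}X_j^{-1}.\tag{3.7}$$
Write $X_j^{-1}=(L_j-1)^{-1}(X_{j-1}^{-1}-X_j^{-1})$. The first factor is $O(j^{1/2})$, and its successive differences are $O(j^{-1/2})$. Summation by parts gives $|K_{n,m}|\le Cm^{1/2}\ln m$.

Hence, for large $n_0$, the iterations of (3.7) converge uniformly in $z$ and $n\ge n_0$ to its unique bounded solution, and $u_n\to1$. It follows from (3.7) that
$$u_{n+1}-u_n=-X_n^{-1}\sum_{m>n}X_{m-1}R_mu_m=O(n^{-1}),$$
which also implies (3.6). ∎

### 3.3. Asymptotics of the polynomials

The sequence $W_n=p_{n+1}f_n-p_nf_{n+1}$ obeys $W_n=\gamma_nW_{n-1}$. Therefore the limit
$$D(z)=\frac1{2\sqrt w}\lim_{n\to\infty}n^{2-z}W_n$$
exists locally uniformly in $\mathbb C_0^*$. We call $D$ the Jost function.

**Theorem 3.2.** *Locally uniformly in $z\in\mathbb C_0$,*
$$p_n(z)=(D(z)+o(1))\,n^\alpha e^{2\sqrt{wn}}.\tag{3.8}$$
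*For $t>0$ we have $D(t+i0)=|D|e^{i\eta(t)}\ne0$ and, locally uniformly in $t$,*
$$\begin{aligned}p_n(t)&=2|D|n^\alpha\big(\cos(2\sqrt{tn}-\eta(t))+o(1)\big),\\ p_n(t)-p_{n+1}(t)&=2|D|n^\alpha\sqrt{t/n}\,\big(\sin(2\sqrt{tn}-\eta(t))+o(1)\big).\end{aligned}\tag{3.9}$$

*Proof.* We have
$$\frac{p_{n+1}}{f_{n+1}}-\frac{p_n}{f_n}=\frac{W_n}{f_nf_{n+1}}=(D+o(1))\big(e^{4\sqrt{w(n+1)}}-e^{4\sqrt{wn}}\big).$$
If $\operatorname{Re}\sqrt w>0$, the moduli of the first $n$ differences on the right sum to $O(|e^{4\sqrt{wn}}|)$. Summation yields (3.8).

If $z=t+i0$, then $\sqrt w=-i\sqrt t$ and $\bar f_n$ is also a solution. By Theorem 3.1,
$$n^{2-t}(\bar f_{n+1}f_n-\bar f_nf_{n+1})\to2\sqrt w.$$
Hence $p_n=D\bar f_n+\bar Df_n$, which gives (3.9). Since $c_n>0$ for $n>s$, two consecutive $p_n$ cannot both vanish. Thus $D\neq0$. ∎

### 3.4. The reflection coefficient

**Lemma 3.3.** *Let $w>0$, $k\in\mathbb R$ and $a_n=(a+o(1))n^{k/2-3/4}e^{2\sqrt{wn}}$. Then*
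$$\sum_n a_n(1-1/R)^n=\big(2\sqrt\pi\,a\,w^{k/2-1/4}e^{-w/2}+o(1)\big)R^ke^{wR},\qquad R\to+\infty.$$

*Proof.* For the Laguerre polynomials $a_n=L_n^{(k-1)}(-w)$, the sum equals $R^ke^{w(R-1)}$. By Perron's formula ([22], Theorem 8.22.3), they satisfy the hypothesis with $a=(2\sqrt\pi)^{-1}e^{-w/2}w^{1/4-k/2}$. These coefficients are eventually positive and their sum tends to infinity with $R$. The general case follows by comparison. ∎

We mark by a circle all quantities corresponding to $s=1$, $\lambda=0$.

**Theorem 3.4.** *For $z\in\mathbb C_0$ we have*
$$D^\circ(z)=(2\sqrt\pi)^{-1}w^{w/2-3/4}e^{-w/2},\tag{3.10}$$
$$B(\omega)=Q(z)\Gamma(1+z)e^{-w}w^{w-1}F(z),\qquad F:=\frac D{D^\circ}=\lim_{n\to\infty}\frac{P_n}{P_n^\circ}.\tag{3.11}$$

*Proof.* By analyticity we may suppose that $-1<z<0$. Then $\psi_+(-\omega)$ decays as $x\to+\infty$, and $B=\lim_{x\to+\infty}e^{zx}g$. Relations (3.4), (3.8) and Lemma 3.3 with $k=w$, $R=r$ give
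$$B=Q(z)\,\Gamma(1+z)\,2\sqrt\pi\,w^{w/2-1/4}e^{-w/2}D(z).\tag{3.12}$$

Now put $g_0^\circ=0$ and $g_n^\circ=P_n^\circ/(n!(1+z)_n)$ for $n\ge1$. Then
$$E_n:=(n+1+z)g^\circ_{n+1}-2ng^\circ_n+(n-1)g^\circ_{n-1}=0,\qquad n\ge1.\tag{3.13}$$
Hence $g^\circ=\sum g_n^\circ\zeta^n$ satisfies $dg^\circ/dx+zg^\circ=\zeta$, so that
$$\lim_{x\to+\infty}e^{zx}g^\circ=\int_1^\infty e^{zr}(r-1)^z\,dr=\Gamma(1+z)e^{-w}w^{w-1}.$$
By Lemma 3.3, this limit is also given by (3.12) with $QD$ replaced by $D^\circ$. Both formulas follow. ∎

Multiplying (3.11) at $\omega$ and $-\omega$, we find that, for $\omega\in\Pi$,
$$G(\omega)=\frac{H(\omega)}{e^{4\pi\omega}-1},\qquad H(\omega)=\frac\pi\omega\,Q(z)Q(-z)F(z)F(-z).\tag{3.14}$$
The function $H$ is continuous up to the imaginary axis, away from $0$.

## 4. Zeros and phase of the Jost function

### 4.1. Zeros of the polynomials

For $t\ge0$ set
$$\beta_n(t)=\int_0^\infty\frac{e^{-(n+1/2+t)u}}{2\cosh(u/2)}\,du.$$
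Then
$$\beta_{n-1}+\beta_n=\frac1{n+t}\quad(n\ge1),\qquad \frac1{2(n+1+t)}\le\beta_n\le\frac1{2(n+1/2+t)}.\tag{4.1}$$
Let $N_n(t)$ be the number of zeros of $P_n$ in $(0,t)$.

**Lemma 4.1.** *All zeros of $P_n$ are positive and simple, and $P_n(0)>0$. The number $N_n(t)$ equals the number of sign changes in $P_s(t),\dots,P_n(t)$. Moreover, $N_n\le N_n^\circ$ if $s\ge1$, and $N_n\le N_n^\circ+1$ if $s=0$.*

*Proof.* For $k>s$ we have
$$\frac{c_k}{b_{k-1}b_k}=\frac{1+t/k}{4\rho_k},\qquad \rho_k=1+\frac{\Lambda^2+4\lambda k^2}{4k^2(k^2-s^2)}.$$
The numbers $\rho_k$ are nonincreasing and tend to $1$. Put
$$\ln d_k=\sum_{j\ge1}(-1)^{j-1}\ln\rho_{k+j}\ge0,\qquad \ln e_k(t)=\int_0^t\beta_k(u)\,du.$$
Then $d_{k-1}d_k=\rho_k$ and $e_{k-1}e_k=1+t/k$. It follows that $P_n(t)$ is a positive multiple of $\det J(t)$. Here $J(t)$ is the Jacobi matrix with off-diagonal entries $1$ and diagonal entries $2d_k/e_k(t)$, $s\le k<n$.

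The eigenvalues of $J(t)$ are simple, positive at $t=0$, and strictly decreasing. The diagonal tends to zero as $t\to\infty$, so at least $\lfloor(n-s)/2\rfloor$ of them cross zero. Since $\deg P_n\le\lfloor(n-s)/2\rfloor$, this accounts for all zeros of $P_n$.

Thus $N_n(t)$ is the number of negative eigenvalues of $J(t)$, which is the number of sign changes among its leading minors. Finally, $d_k^\circ=1$, and the last assertion follows from the min-max principle. ∎

By (3.8) and Hurwitz's theorem, $D$ has no zeros in $\mathbb C_0$, and $D>0$ on the negative half-axis. We choose the logarithms of $D$ and $F$ to be real there. This fixes the continuous phase $\eta$. By (3.10),
$$\arg F(t+i0)=\eta(t)-\pi t/2-3\pi/4.\tag{4.2}$$
For $\operatorname{Im}z>0$, factorization of the polynomials gives
$$\operatorname{Im}\ln\frac{P_n(z)}{wP_n^\circ(z)}=\int_0^\infty\big(N_n^\circ(t)-N_n(t)+1\big)\operatorname{Im}\frac1{t-z}\,dt\ge0.$$
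Locally uniform convergence of Herglotz functions implies vague convergence of their measures. We therefore have

**Corollary 4.2.** *The function $\Theta(z)=\ln(F(z)/w)$ satisfies $\operatorname{Im}\Theta\ge0$ for $\operatorname{Im}z>0$. Moreover, $N_n^\circ-N_n\to\pi^{-1}\arg F(\cdot+i0)$ in the sense of distributions on $(0,\infty)$.*

### 4.2. A virial inequality

Let $z=t>0$, and let a dot denote $d/dt$. Put
$$C_n=c_{s+1}\cdots c_n,\qquad U_n=P_n^2/C_n,\qquad Z_n=P_nP_{n+1}/C_n,$$
with $C_s=1$ and $U_{s-1}=Z_{s-1}=0$. Equation (3.3) implies
$$Z_n+Z_{n-1}=b_nU_n,\qquad c_{n+1}U_{n+1}-c_nU_{n-1}=b_n(Z_n-Z_{n-1}).\tag{4.3}$$
Differentiating (3.3), we see that $(\dot P_nP_{n+1}-P_n\dot P_{n+1})/C_n$ changes by $Z_{n-1}/(n+t)$ in passing from $n-1$ to $n$. By (4.1) and (4.3), this yields
$$S_n:=\frac{\dot P_nP_{n+1}-P_n\dot P_{n+1}}{C_n}+\beta_nZ_n=\sum_{k=s}^n\beta_kb_kU_k>0.\tag{4.4}$$

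For $n\ge1$ introduce the weights
$$h_n=\frac12\Big(\frac1n+\frac1{n+1}\Big),\qquad \chi_n=n+\frac\Lambda{2n}.$$
If $s=0$, we also set $h_0=2$ and $\chi_0=2\Lambda-\chi_1$. Then $b_nh_n=\chi_n+\chi_{n+1}$ for all $n\ge s$. Taking differences and using (4.3), we obtain
$$T_n:=c_{n+1}(h_nU_{n+1}+h_{n+1}U_n)-2\chi_{n+1}Z_n=\sum_{k=s}^n\nu_kU_k,\tag{4.5}$$
where
$$\nu_n=c_{n+1}h_{n+1}-c_nh_{n-1}-b_n(\chi_{n+1}-\chi_n)$$
and $c_sh_{s-1}$ is understood to be zero.

**Lemma 4.3.** *Suppose that $s\ge1$ and $\lambda\ge0$, or that $s=0$ and $\lambda=\ell(\ell+1)$ with $\ell=1,2,\dots$. Then $tS_n\le T_n$.*

*Proof.* Put $y=n+1/2$ and $\tau=ty$. By (4.1), (4.4) and (4.5), it suffices to show that
$$\Delta_n:=(y^2+\tau)\Big(\nu_n-\frac{tb_n}{2(y+t)}\Big)\ge0.$$
Direct calculation gives
$$\nu_n=\tau+\frac{\Lambda^2}{2n(n+1)}+(s^2-1)\frac{\tau+3/2}{(n-1)(n+2)},\qquad n\ge2,$$
and
$$(y^2+\tau)\Big(\tau-\frac{tb_n}{2(y+t)}\Big)=\tau^2-\Big(\frac\Lambda2-\frac14\Big)\tau.$$
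For $s=n=1$ we have $\nu_1=1+5t/2+\Lambda^2/4$. Thus, for all $n\ge s\ge1$,
$$\Delta_n\ge\tau^2-|\Lambda|\tau/2+\Lambda^2/2\ge0.$$

Let $s=0$, so that $\Lambda=3$ or $\Lambda\ge7$. The first two inequalities follow from
$$\nu_0=\frac34(1+t)+\Lambda(\Lambda-2)>\frac{\Lambda t}{1+2t},\qquad \nu_1=\frac23+\frac{4t}3+\frac{\Lambda^2}4>\frac{(4+\Lambda)t}{3+2t}.$$
For $n\ge2$ we have $(n-1)(n+2)\ge16y^2/25$. With $\theta=y^{-2}\in[0,4/25]$ and $K=\Lambda^2/2-75/32$, it follows that
$$\Delta_n\ge\Big(1-\frac{25\theta}{16}\Big)\tau^2-\Big(\frac\Lambda2+\frac{21}{16}-\theta K\Big)\tau+K.$$
If $\Lambda\ge7$, the right-hand side is at least $\frac34\tau^2-(\frac\Lambda2+\frac{21}{16})\tau+K$. This is positive because $(\frac\Lambda2+\frac{21}{16})^2\le\Lambda^2/2<3K$.

If $\Lambda=3$, we use linearity in $\theta$. At the endpoints of the interval for $\theta$ we get
$$\tau^2-\frac{45}{16}\tau+\frac{69}{32}\qquad\text{and}\qquad\frac34\tau^2-\frac{987}{400}\tau+\frac{69}{32}.$$
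Both discriminants are negative. ∎

### 4.3. Monotonicity of the phase

Define a Prüfer angle $\phi_n(t)$, smooth in $t>0$, by
$$\frac{P_{n+1}}{P_n}=N^2(1-\xi),\qquad \xi=\sqrt{t/N}\,\tan\phi_n,\qquad N=n+1.$$
According to (3.9), up to a constant multiple of $\pi$,
$$\phi_n(t)=2\sqrt{tn}-\eta(t)+o(1)\tag{4.6}$$
locally uniformly in $t$.

**Theorem 4.4.** *Let $\lambda=\ell(\ell+1)$ and $\ell\ge s$. Then $\eta$ is nondecreasing on $(0,\infty)$.*

*Proof.* First let the assumptions of Lemma 4.3 hold. Dividing its inequality by $N^2U_n$, we get
$$t\dot\xi\le N^2h_n(1-\xi)^2-(2\chi_N+t\beta_n)(1-\xi)+c_Nh_NN^{-2}.$$
Up to errors $O(N^{-1})$, locally uniformly in $t$, the three coefficients are $N+1/2$, $2N$ and $N+t-1/2$. Therefore
$$t\dot\xi\le t-\xi+(N+1/2)\xi^2+O\big((1+\xi^2)N^{-1}\big).$$
In terms of the angle, this reads
$$\dot\phi_n\le\sqrt{N/t}-\frac3{4t}\sin2\phi_n+O(N^{-1/2}).$$
By continuity, the last inequality also holds at the zeros of $P_n$.

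Integrate it over $[t_1,t_2]\subset(0,\infty)$ and use (4.6). The integral of the oscillating term tends to zero by the Riemann–Lebesgue lemma. In the limit $n\to\infty$ we find that $\eta(t_1)\le\eta(t_2)$.

There remains the case $s=\ell=0$, where $V=r''/r$. The Darboux transformation $\psi\mapsto\psi'-(r'/r)\psi$ leads to the potential
$$V-2(r'/r)'=(r-1)(2r-3)r^{-4}.$$
This is (1.1) with $s=2$, $\lambda=2$, a case already covered. Since $r'/r\to0$ as $x\to\pm\infty$, the transformation changes only the sign of $B$. By (3.11), the two Jost functions differ by the factor $3w$. Their phases on the cut thus differ by a constant. ∎

We will also need a pointwise form of Corollary 4.2.

**Lemma 4.5.** *For every $t>0$,*
$$\limsup_{n\to\infty}\big|N_n^\circ(t)-N_n(t)-\pi^{-1}\arg F(t+i0)\big|\le1.$$

*Proof.* By (4.4), $\dot\phi_n>0$ at each zero of $P_n$. Hence the branch of $\phi_n$ can be chosen so that $N_n=\lceil\phi_n/\pi-1/2\rceil$. Then $N_n-\phi_n/\pi$ is a sawtooth function of $\phi_n$ with mean zero and modulus at most $1/2$. By (4.6), it tends to zero as a distribution. The same applies to $\phi_n^\circ$.

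By (4.6), $\phi_n^\circ-\phi_n=\arg F+\pi k_n+o(1)$ with integers $k_n$ independent of $t$. Corollary 4.2 shows that $k_n=0$ for large $n$. ∎

## 5. Imaginary frequencies

From now on, $\lambda=\ell(\ell+1)$ and $\ell\ge s$. In this section $\omega=-it/2+0$ with $t>0$. For $r<1$ we use the real variable $\hat x=r+\ln(1-r)$. Continuation through the upper half of the $r$-plane gives $x=\hat x+i\pi$.

### 5.1. Solutions near $r=0$

Let $v=1/\zeta=r/(r-1)$. A series $\sum a_nv^{n+1}$ solves (3.1) with $z=t$ if
$$((n+1)^2-s^2)a_{n+1}-b_na_n+n(n-t)a_{n-1}=0.\tag{5.1}$$
Therefore
$$\varphi_1=e^{t\hat x/2}\sum_{n\ge s}\frac{P_n(-t)}{(n-s)!\,(n+s)!}\,v^{n+1}$$
is a positive solution of (1.1) for $r<0$. By (3.8), (3.10) and Lemma 3.3 with $w=t$, $k=-t$, $R=1-r$, we have
$$\varphi_1\sim t^{-1}F(-t)e^{-t\hat x/2},\qquad r\to-\infty.\tag{5.2}$$

A second Frobenius solution is
$$\varphi_2=-Q(t)Q(-t)\,\varphi_1\ln v+e^{t\hat x/2}q(v),\qquad W[\varphi_1,\varphi_2]=1,\tag{5.3}$$
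where $q$ is a convergent Laurent series with real coefficients. For $s=0$ we take $q=O(v^2)$. For $s=1$ and $s=2$, recurrence (5.1) gives, respectively,
$$q=1-\lambda v+\cdots,\qquad q=\frac6v-2(\lambda+1)+\frac{Q(t)}2v-\frac{(\lambda-3)Q(t)}6v^2+\cdots.$$
In these two cases, let $c$ be the coefficient of $\varphi_1\ln v$. At $n=s-1$ the first term of (5.1) is replaced by $c/(2s-1)!$, which gives $c=-Q(t)Q(-t)$. The Wronskian is evaluated as $v\to0$, using $d/d\hat x=-v^{-1}(1-v)^2d/dv$.

Let $\varphi\sim e^{t\hat x/2}$ be the real solution decaying as $r\to-\infty$. By (5.2), $W[\varphi_1,\varphi]=F(-t)$. Thus
$$\varphi=F(-t)\varphi_2+C\varphi_1,\qquad C\in\mathbb R.\tag{5.4}$$

### 5.2. An identity for the boundary values

**Theorem 5.1.** *For $\omega=-it/2+0$, $t>0$, we have*
$$|1-H(\omega)|^2=1+\frac{4\pi^2t^{t-1}e^{-t}}{\Gamma(t+1)}\,Q(t)\,Q(-t)^2F(-t)^3A(it/2).\tag{5.5}$$
*In particular, $|1-H(\omega)|>1$ unless $s=2$ and $t=n_*$.*

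*Proof.* By continuity, it suffices to prove (5.5) for noninteger $t$. Continue $\psi_+(\omega)$ to the upper half of the $r$-plane. Since $\arg\omega=-\pi/2$, its definition shows that it equals $e^{i\pi t/2}\varphi$ for $r<0$.

We calculate in two ways the flux $\operatorname{Im}(\bar\psi_+\psi_+')$, which is constant on $0<r<1$.

When we pass above $r=0$, the function $\ln v$ becomes $\ln|v|-i\pi$. By (5.3) and (5.4), the flux equals $-\pi Q(t)Q(-t)F(-t)^2$.

When we pass above $r=1$, the solutions $\psi_-(\mp\omega)$ become $e^{\pm i\pi t/2}y_\pm$, where $y_\pm$ are real and $W[y_-,y_+]=t$. By (1.2), the flux equals $-t\operatorname{Im}\big(e^{i\pi t}A(\omega)\overline{B(-\omega)}\big)$.

Equate these expressions and multiply by the real number $A(-\omega)B(\omega)$. In view of (1.3),
$$\operatorname{Im}\big(e^{i\pi t}(1+G)\bar G\big)=\pi t^{-1}Q(t)Q(-t)F(-t)^2A(it/2)B(-it/2).$$
On the other hand, $1-H=(1+G)-e^{-2\pi it}G$, whence
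$$|1-H|^2=1+4\sin(\pi t)\operatorname{Im}\big(e^{i\pi t}(1+G)\bar G\big).$$
Substitution of (3.11) and of the equality $\sin(\pi t)\Gamma(1-t)=\pi/\Gamma(t)$ gives (5.5).

Finally, for $z=t$ the function $g$ satisfies
$$g(x)=1+t^{-1}\int_{-\infty}^x(1-e^{-t(x-u)})V(u)g(u)\,du,$$
and $A(it/2)=g(+\infty)$. Since $V>0$,
$$A(it/2)\ge1+t^{-1}\int V\,dx.\tag{5.6}$$
Together with $Q(t)>0$ and $F(-t)>0$, this proves the last assertion. ∎

### 5.3. The algebraically special frequency

Let $s=2$. Here we use the elementary solution of (1.1) available at $\omega_*$; see [4, 13]. We have $Q(z)Q(-z)=9(n_*^2+4\omega^2)$, and $n_*$ is an integer. Hence, by (3.14), $G$ extends continuously from $\Pi$ to $\omega_*$, and
$$G(\omega_*)=18F(-n_*)F(n_*+i0).\tag{5.7}$$

**Proposition 5.2.** *We have $\Psi(\omega_*)=u_*-2\pi i(n_*+1/2)$ with $u_*>0$.*

*Proof.* Write $t=n_*$ and $\mu=\lambda-2\ge4$, so that $3t=\lambda\mu$.

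We first find $F(t+i0)$. Substitute $(\lambda+1)g_n^\circ-3g_{n-1}^\circ$ for $g_n$ in the left-hand side of (3.2), with $z=t$ and $n\ge2$. The result is $(\lambda+1)(n+1)E_n-3(n+2)E_{n-1}$, which vanishes by (3.13). Normalizing at $n=2$, where $P_1^\circ=1$ and $P_2^\circ=4$, we obtain
$$-2\mu^2P_n(t)=(\lambda+1)P_n^\circ(t)-3n(n+t)P_{n-1}^\circ(t).\tag{5.8}$$
Now (3.9) shows that $F(t+i0)=-1/(2\mu)$.

By (5.8), the numbers $-P_2,\dots,-P_n$ are positive multiples of the successive differences of the sequence $((\lambda+1)/3)^kg_k^\circ$, $1\le k\le n$. Taking differences loses at most one sign change, so $N_n^\circ(t)-N_n(t)\le1$. Lemma 4.5 gives $\arg F(t+i0)\le2\pi$. This argument is nonnegative by Lemma 4.1 and Corollary 4.2, and it is an odd multiple of $\pi$. Hence it equals $\pi$.

With a constant $C>0$, formula (3.14) can be written as
$$G=C\omega^{-2}e^{-2\pi\omega}F(z)F(-z)\prod_{k\ge1,\ k\ne n_*}(1+4\omega^2/k^2)^{-1}.$$
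Adding the arguments of the factors, we find that
$$\arg G(\omega_*)=\pi+\pi n_*+\pi+\pi(n_*-1)=2\pi(n_*+1/2).$$

It remains to prove that $|G(\omega_*)|<1$. The polynomial $\lambda+1-3\zeta$ solves (3.1) with $z=-t$. Therefore $y=(\mu+3/r)e^{-t\hat x/2}$ solves (1.1), and $W[y,\varphi]=\mu t$. The ratio $\varphi/y$ tends to $0$ as $r\to-\infty$. By (5.3) and (5.4), it tends to $-2F(-t)$ as $r\to0$. Integrating its derivative and setting $u=-r$, we get
$$-2F(-t)=\mu t\int_0^\infty\frac{u^3(1+u)^{t-1}e^{-tu}}{(3-\mu u)^2}\,du,\tag{5.9}$$
where the path avoids the point $u=3/\mu$.

Put $I_k=\int_0^\infty u^k(1+u)^{t-2}e^{-tu}du$, and note that
$$\frac d{du}\big(u^k(1+u)^{t-1}e^{-tu}\big)=u^{k-1}\big(k+(k-1)u-tu^2\big)(1+u)^{t-2}e^{-tu}.$$
For $k=0,1,2$, integration yields $tI_1=1-I_0$, $tI_2=I_0$ and $t^2I_3=2-I_0$. For $k=3$, the quadratic factor equals $(3-\mu u)(1+\lambda u/3)$. Integration by parts in (5.9) now gives
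$$2F(-t)=t(I_2+\lambda I_3/3)=I_0+(2-I_0)/\mu.$$
Since $1+u<e^u$ for $u>0$, we have $I_0<1/2$. By (5.7),
$$|G(\omega_*)|=\frac9\mu F(-t)<\frac9{2\mu}\Big(\frac12+\frac3{2\mu}\Big)\le\frac{63}{64}.\qquad∎$$

## 6. Spectral results

### 6.1. Proof of Theorem 2.1

The function $F$ has no zeros. The only possible zero of $Q$ is $z=-n_*$, and in (3.11) it is cancelled by a pole of $\Gamma(1+z)$. Thus $B$ has no zeros.

By Corollary 4.2 and (4.2), $\Theta$ has the Herglotz representation
$$\Theta(z)=C_0+C_1z-\frac{C_2}z+\frac1\pi\int_0^\infty\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\vartheta(t)\,dt,\tag{6.1}$$
where $\vartheta=\eta-\pi t/2+\pi/4\ge0$ and $\int\vartheta\,(1+t^2)^{-1}dt<\infty$. Since $\eta$ is nondecreasing, $\eta(0+)$ is finite and $\eta(t)=O(t)$ at infinity.

The terms containing $C_1$ and $C_2$ cancel in $\Theta(z)+\Theta(-z)$. We integrate by parts and use the equality
$$\int_0^\infty\ln\frac{t^2+4\omega^2}{t^2+1}\,dt=\pi(2\omega-1).$$
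This yields, with $C>0$ and real $\kappa_0$,
$$F(z)F(-z)=C\omega^{-\kappa_0}\exp\Big(\pi\omega-\frac1\pi\int_{(0,\infty)}\ln\frac{t^2+4\omega^2}{t^2+1}\,d\eta(t)\Big).\tag{6.2}$$
Next,
$$\frac d{d\omega}\ln(e^{4\pi\omega}-1)=2\pi+\frac1\omega+\sum_{k\ge1}\frac{8\omega}{k^2+4\omega^2}.$$
Hence (3.14) implies (2.1) with a real $\kappa$. The measure $\sigma$ is the sum of $\pi^{-1}d\eta$ and unit masses at the positive integers. If $s=2$, the factor $Q(z)Q(-z)$ removes the mass at $n_*$. In all cases $\sigma$ is positive.

To estimate $\kappa$, note that $G=\omega^{-\kappa+o(1)}$ as $\omega\to+0$. For real $\omega$, consider
$$\mathcal E(x,\omega)=|\psi_-'|^2+(\omega^2-V)|\psi_-|^2.$$
Its derivative in $x$ is $-V'|\psi_-|^2$, which is nonnegative for large $x$. For $\omega>0$, its limit at $+\infty$ is $2\omega^2(1+2G)$.

At $\omega=0$ the solution $\psi_-$ is increasing and convex, and hence unbounded. The point $r=\infty$ is then a regular singular point, so that $\psi_-\sim cr^{\ell+1}$ with $c>0$. Consequently $\mathcal E(x,0)\sim c^2(\ell+1)r^{2\ell}>0$.

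Fixing a large $x$ and using continuity in $\omega$, we see that $G\ge c_1\omega^{-2}$ with $c_1>0$ for small $\omega>0$. Therefore $\kappa\ge2$.

All terms in (2.1) now have positive real parts in $\Pi$. Integration along a segment gives
$$\operatorname{Re}\frac{\Psi(\omega)-\Psi(\tilde\omega)}{\omega-\tilde\omega}>\pi,\qquad \omega,\tilde\omega\in\Pi,\quad\omega\ne\tilde\omega.\tag{6.3}$$
This proves univalence. ∎

Since $|t^2+4\omega^2|\le t^2+4|\omega|^2$, the integrated form of (2.1) also shows that
$$|G(\omega)|\ge G(|\omega|)\to\infty\qquad\text{as }\omega\to0,\ \omega\in\Pi.\tag{6.4}$$

### 6.2. Proof of Theorem 2.3

If $\omega\in\Pi$ and $\operatorname{Im}\omega<0$, then $A(-\omega)$ is finite and nonzero. By (1.3), the zeros of $A$ in this quadrant coincide, with multiplicities, with those of $1+e^{-\Psi}$. They are simple because $d\Psi/d\omega\ne0$.

Since $\operatorname{Im}\Psi$ has the sign of $\operatorname{Im}\omega$, these zeros are the solutions of (2.2). Inequality (6.3) shows that each equation has at most one solution. It also gives $\operatorname{Re}\big(i(\omega_n-\omega_m)\big)>0$ for $n>m$, which is assertion $3^0$.

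Next, suppose that $G$ has a limit value $-\theta\in[-1,0]$ at a point $\tilde\omega\in i(-\infty,0]$. By (6.4), $\tilde\omega\ne0$. Then
$$|1-H(\tilde\omega)|=|1-\theta+\theta e^{4\pi\tilde\omega}|\le1.$$
By Theorem 5.1, this is possible only if $s=2$ and $\tilde\omega=\omega_*$. At that point $G\neq-1$ by Proposition 5.2. Hence $A$ does not vanish on the right edge of its cut. By symmetry, assertion $1^0$ follows.

It remains to decide which equations (2.2) are solvable. Fix $n$, with $n\ne n_*$ if $s=2$. On every vertical line in $\Pi$, the derivative of $\operatorname{Im}\Psi$ with respect to $\operatorname{Im}\omega$ exceeds $\pi$. Therefore the set
$$\operatorname{Im}\Psi=-2\pi(n+1/2)$$
is a smooth graph over $0<\operatorname{Re}\omega<\infty$, lying in the strip $-(2n+1)<\operatorname{Im}\omega<0$. Along it,
$$\frac{d\operatorname{Re}\omega}{d\operatorname{Re}\Psi}=\operatorname{Re}\frac1{d\Psi/d\omega}\in(0,1/\pi).$$
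Thus $\operatorname{Re}\Psi$ increases along the graph and tends to $+\infty$.

If (2.2) had no solution, we would have $-1<G<0$ on the whole graph. Take a limit point of the graph as $\operatorname{Re}\omega\to0$. As shown above, necessarily $s=2$ and this point is $\omega_*$. Proposition 5.2 then gives $n=n_*$, a contradiction.

Finally, let $s=2$ and suppose that $\omega\in\Pi$ solves (2.2) with $n=n_*$. Then
$$\operatorname{Re}\frac{\Psi(\omega)-\Psi(\omega_*)}{\omega-\omega_*}=-u_*\operatorname{Re}\frac1{\omega-\omega_*}<0.$$
This contradicts (6.3) in the limit $\tilde\omega\to\omega_*$. ∎

### 6.3. Proof of Theorem 2.4

Let $s=0$. For $r=-u<0$ put $X=-\hat x=u-\ln(1+u)$. Comparison of derivatives shows that $X\le u^2/(2\sqrt{1+u})$. Hence
$$V\ge-(1+u)u^{-4}\ge-(2X)^{-2}.$$
The equation with potential $-(2X)^{-2}$ and $\omega^2=-t^2/4$ has the solution $\varphi_0=\sqrt{2X}\,\mathrm I_0(tX/2)$, where $\mathrm I_0$ is the modified Bessel function.

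As $u\to0$, we have $\varphi_1/\varphi_0\to1$ and $\varphi_0^2\,d(\varphi_1/\varphi_0)/dX\to0$. The latter expression has derivative $(V+(2X)^{-2})\varphi_0\varphi_1\ge0$ in $X$. Therefore $\varphi_1\ge\varphi_0$. Letting $X\to\infty$ and using (5.2), we obtain
$$F(-t)\ge\sqrt{2t/\pi}.$$

Since $\int V\,dx=\lambda+1/2$, estimate (5.6) gives $A(it/2)\ge1+1/(2t)$. We also use the classical bound $\Gamma(t+1)<\sqrt{2\pi(t+1/2)}\,(t/e)^t$. Substituting these three inequalities into (5.5), we find that $|1-H|>3$ on the negative imaginary half-axis. By conjugation, the same holds on the positive one. Equivalently,
$$|H^{-1}+1/8|<3/8.\tag{6.5}$$

It follows from (3.14) and (6.2) that $|H(\omega)|\ge e^{-\pi|\omega|}H(|\omega|)$ in $\Pi$. On the positive half-axis, $H\ge c/\omega$ near zero, and $\ln H=o(\omega)$ at infinity by (6.1). Thus $H^{-1}$ is of exponential type and tends to zero at the origin.

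For every $\varepsilon>0$, the function $e^{-\varepsilon\omega}H^{-1}$ is bounded on the sides of both quadrants of $\Pi$. By the Phragmén–Lindelöf principle it is bounded in $\Pi$, and hence its modulus does not exceed the boundary bound $1/2$. Letting $\varepsilon\to0$, we see that $H^{-1}$ is bounded. The maximum principle now extends (6.5) to all of $\Pi$.

At a quasinormal frequency we have $G=-1$, that is, $e^{4\pi\omega_n}=1-H(\omega_n)$. Consequently $e^{4\pi\operatorname{Re}\omega_n}>3$. ∎
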